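\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title[Periodic orbits of Markov semigroups with finite range]
{Imaginary Eigenvalues and Periodic Orbits of Markov Semigroups with Finite Range Interaction}
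\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a translation invariant nearest neighbor interacting particle system on $\Z^2$, with finitely many states per site, that has a non-constant periodic orbit of translation invariant probability measures. It induces a positive, irreducible and contractive $C_0$-semigroup whose generator has non-trivial peripheral point spectrum. Hence the theorem of Mountford and of Ram\'irez and Varadhan, that all limit points of a one-dimensional system are stationary, fails in every higher dimension.

More generally, we show that a finitely generated group carries a finite range system with a non-constant periodic orbit if and only if it is not virtually cyclic.
\end{abstract}
\maketitle

\section{Introduction}

A Markov chain in continuous time cannot be periodic. E.~B.~Davies \cite{davies} gave this fact a spectral form: the generator of a positive contraction semigroup on $\ell^p$ has no eigenvalue in $i\R\setminus\{0\}$. V.~Keicher \cite{keicher} extended it to bounded positive semigroups on atomic Banach lattices with order continuous norm, and G.~Greiner \cite{greiner} had obtained the same conclusion for semigroups of kernel operators on $L^p$. For a bounded, positive and irreducible semigroup, M.~Gerlach \cite{gerlach} showed that it suffices for one operator to dominate a non-zero compact or kernel operator. In the second case, and in the presence of a fixed point, he deduced strong convergence from a zero-two law. We refer to \cite{gg} for a general theory of such convergence theorems and to \cite{msv} for a recent limitation.

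How far does this automatic aperiodicity of continuous time reach? The basic positive semigroups beyond the scope of these results are those of interacting particle systems \cite{liggett}. Here a finite Markov chain sits at each site of a lattice, and its jump rates depend on the states of the nearby sites. The laws at two different times are typically mutually singular, so the usual zero-two law gives no information. Nevertheless, T.~S.~Mountford \cite{mountford} proved that for a system of finite range on $\Z$ every limit point of every orbit is stationary, and A.~F.~Ram\'irez and S.~R.~S.~Varadhan \cite{rv} found a proof by relative entropy. Neither reversibility nor positivity of the rates is needed.

To the best of our knowledge, it has remained open whether the same is true on $\Z^2$. Periodic orbits were constructed by B.~Jahnel and C.~K\"ulske \cite{jk14} in dimension three, and by B.~Jahnel and J.~K\"oppl \cite{jk-periodic} in dimensions one and two. These examples use interactions of infinite range. For short range systems in the plane, the available evidence points towards aperiodicity. It holds under a reversibility assumption \cite{jk-reversible}, and it is predicted for generic noisy systems by the theory of kinetic roughening \cite{gmsb}; see also the discussion of periodic behavior in \cite{swart}.

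We decide the question for all lattices and, more generally, for all Cayley graphs. By a \emph{local semigroup} on a group $G$ we mean the Markov semigroup of a translation invariant particle system on $G$ with finite range and finitely many states per site. The following theorem is proved in Section~\ref{sec:main}.

\begin{thm*}
For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $G$ has a finite or infinite cyclic subgroup of finite index.
\item Every local semigroup $(T(t))_{t\ge0}$ on $G$ satisfies
\[ \lim_{t\to\infty}\|T(t+\tau)f-T(t)f\|_\infty=0 \]
for all continuous functions $f$ and all $\tau>0$.
\item If a local semigroup on $G$ is irreducible on $L^2(m)$ for an invariant probability measure $m$, then its generator on this space has no eigenvalue in $i\R\setminus\{0\}$.
\item For every local semigroup on $G$, all periodic orbits of probability measures are constant.
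\end{enumerate}
On $\Z^d$, $d\ge2$, there is a nearest neighbor system with a non-constant periodic orbit that consists of translation invariant measures.
\end{thm*}

The implication from (i) to (ii) is the known one-dimensional result. What is new is the construction of periodic orbits in all other cases. Part of the local state in our examples never changes, so some of the jump rates vanish. We make no claim about systems whose rates are all strictly positive.

The orbit is a square wave that arrives from infinity. Sending it over a distance $\ell$ through a chain of sites blurs its jumps by about $\ell^{1/2}$. Averaging $N$ independent copies reduces the blur by the factor $N^{1/2}$. In the plane there is room for only about $\ell$ disjoint chains of length $\ell$, so these two effects are in exact balance. We break the balance by also averaging over many consecutive periods of a slow wave, and we then raise the frequency before the signal is passed on. Both operations are performed by the majority of three delayed copies of the signal. Section~\ref{sec:clock} contains this construction, and Section~\ref{sec:main} places it on the group.

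Amplification by iterated majorities goes back to J.~von Neumann \cite{neumann}, and hierarchical designs of particle systems are familiar from the work of P.~G\'acs \cite{gacs}. The frequency tripling is the elementary one of three-phase circuits. So that the theorem can be read without further references on particle systems, the appendix gives a proof of the one-dimensional result.

\section{Notation and Tools}

Throughout, $G$ is a group with a fixed finite symmetric generating set. We write $|g|$ for the word length and $B(r)$ for the ball $\{g:|g|\le r\}$. Distances in $G$ refer to the metric $|g^{-1}h|$.

\subsection{Local Semigroups}
Let $F$ be a finite set and $\Omega=F^G$. For $\eta\in\Omega$, $g\in G$ and $a\in F$, let $\eta^{g,a}$ be the configuration obtained by changing the value at $g$ to $a$.

\begin{definition}
Let $c_a:\Omega\to[0,\infty)$, $a\in F$, be functions that depend on finitely many coordinates. The operator
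\[ Af(\eta)=\sum_{g\in G}\sum_{a\in F}c_a\bigl(\eta(g\,\cdot)\bigr)\bigl(f(\eta^{g,a})-f(\eta)\bigr) \]
is defined on the functions $f$ of finitely many coordinates. Its closure generates a Markov $C_0$-semigroup $(T(t))_{t\ge0}$ on $C(\Omega)$, see \cite[Ch.~I]{liggett}. We call this a \emph{local semigroup on $G$}. It is of \emph{nearest neighbor type} if the $c_a$ depend only on the coordinates in $B(1)$.
\end{definition}

The \emph{orbit} of a probability measure $\nu$ on $\Omega$ is $(T(t)'\nu)_{t\ge0}$, and $\nu$ is \emph{invariant} if its orbit is constant. For an invariant $m$ we obtain a positive contraction $C_0$-semigroup on $L^2(m)$. It is \emph{irreducible} if it leaves no closed ideal invariant other than $\{0\}$ and $L^2(m)$.

\begin{lemma}\label{lem:eigen}
Suppose that a local semigroup has a non-constant periodic orbit. Then there is an invariant probability measure $m$ such that the semigroup is irreducible on $L^2(m)$ and its generator has an eigenvalue in $i\R\setminus\{0\}$.
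\end{lemma}
\begin{proof}
Let $p>0$ be a period, and let $\mathscr P$ be the compact convex set of probability measures fixed by $T(p)'$. The invariant measures form a proper closed convex subset of $\mathscr P$. By the Krein--Milman theorem, some extreme point $\nu$ of $\mathscr P$ is not invariant. Each $T(s)'$ is an affine bijection of $\mathscr P$, so all $\nu_s=T(s)'\nu$ are extreme. The measure $m=\frac1p\int_0^p\nu_s\,ds$ is invariant.

There is $0\ne\alpha\in\frac{2\pi}{p}\Z$ such that $\frac1p\int_0^pe^{-i\alpha s}\nu_s\,ds\neq0$. This measure has a bounded density $h$ with respect to $m$, and
\[ \int (T(t)f)\,h\,dm=e^{i\alpha t}\int fh\,dm\qquad(f\in L^2(m)). \]
For $f=\bar h$, equality in the Cauchy--Schwarz inequality gives $T(t)\bar h=e^{i\alpha t}\bar h$.

Now let $X$ be a Borel set such that the ideal $L^2(X,m)$ is invariant. Then $T(t)\one_X\le\one_X$ holds $m$-almost everywhere, with equality because $m$ is invariant. Thus, for almost every $s$, we have $T(p)\one_X=\one_X$ $\nu_s$-almost everywhere. For such $s$ the restrictions of $\nu_s$ to $X$ and to its complement are fixed by $T(p)'$, so $\nu_s(X)\in\{0,1\}$. In the same way, for each $t$ we have $\nu_{s+t}(X)=\nu_s(X)$ for almost every $s$. Hence $s\mapsto\nu_s(X)$ is essentially constant, and $m(X)\in\{0,1\}$.
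\end{proof}

\subsection{Circuits and Signals}
A \emph{circuit} is a countable directed graph without directed cycles. Each of its nodes carries a spin $\pm1$ and has an independent Poisson clock of rate one. When the clock rings, the spin is updated from the \emph{inputs} of the node, that is, from its in-neighbors. There are two kinds of nodes.
\begin{itemize}
\item A \emph{voter node} has between one and nine inputs. It copies one of them, chosen uniformly and independently at each ring.
\item A \emph{majority node} has three inputs and takes their majority value.
\end{itemize}
A \emph{wire of length $\ell$} is a chain of $\ell$ voter nodes with one input each.

A \emph{signal} is a random right-continuous function $\R\to\{\pm1\}$ with locally finitely many jumps. Suppose that a finite circuit is fed with external signals that are independent of its clocks. We run the clocks on all of $\R$. The spin of a node at time $t$ is then computed from its inputs at the last ring before $t$, so every node carries a well-defined signal. We use two facts repeatedly.
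\begin{enumerate}[(a)]
\item Shifting all external signals in time, or negating all of them, has the same effect on the law of the output.
\item Following a fixed path of $r$ nodes backwards from time $t$ leads to the time $t-\Gamma_r$, where $\Gamma_r$ is a sum of $r$ independent exponential variables of mean one.
\end{enumerate}

A \emph{layout} of a circuit in $G$ assigns a site of $G$ to each node, such that every node is at distance at most one from its inputs and the number of nodes per site is bounded.

\begin{lemma}\label{lem:layout}
If a circuit has a layout in $G$, then there is a local semigroup of nearest neighbor type on $G$ that reproduces its dynamics from suitable initial configurations.
\end{lemma}
\begin{proof}
Suppose that each site holds at most $M$ nodes. Let the state of a site consist of $M$ slots. A slot contains a spin, a flag in $\{0,1\}$ for later use, and an instruction. The instruction either declares the slot idle, or names a kind of node and lists its inputs as elements of $B(1)\times\{1,\dots,M\}$. There are finitely many such states. Each slot executes its instruction at rate one, and flags and instructions never change. This rule is the same at all sites, and the layout is stored in the initial configuration.
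\end{proof}

\subsection{Square Waves and Majorities}
For $P>0$, let $S_P$ be the \emph{square wave} with $S_P=1$ on $[0,P)$ and $S_P(t+P)=-S_P(t)$.

\begin{lemma}\label{lem:triple}
If $\tau=2P/3$, then
\[ \maj\bigl(S_P(t-\tau),S_P(t-2\tau),S_P(t-3\tau)\bigr)=S_{P/3}(t)\qquad(t\in\R). \]
\end{lemma}
\begin{proof}
For $t\in[0,P/3)$ the three values are $-1,1,1$. Increasing $t$ by $P/3$ permutes and negates them.
\end{proof}

The \emph{iterated majority} of $3^n$ bits is computed along a complete ternary tree of depth $n$.

\begin{lemma}\label{lem:amplify}
Let $n$ be sufficiently large and $0.69^n\le\eps\le1$. If $3^n$ independent bits are each equal to $1$ with probability at least $(1+\eps)/2$, then their iterated majority differs from $1$ with probability at most $2^{-2^{n/50}}$.
\end{lemma}
\begin{proof}
One layer turns a lower bound $(1+\beta)/2$ into $(1+\beta')/2$, where $\beta'=(3\beta-\beta^3)/2$. This map is increasing on $[0,1]$ and satisfies $\beta'\ge\beta$. For $\beta\le1/5$ we have $\beta'\ge1.48\,\beta$. Since $0.69\cdot1.48^{0.96}>1$, we reach $\beta\ge1/5$ after $\lceil0.96n\rceil$ layers. After a bounded number of further layers, the error probability is at most $1/6$. Each of the remaining layers, of which there are at least $n/50$, replaces an error bound $q$ by $3q^2$.
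\end{proof}

Let $\gamma_\ell$ be the density of $\Gamma_\ell$. It is unimodal with mode $\ell-1$. By Stirling's formula, $\sqrt\ell\,\gamma_\ell(\ell+\sqrt\ell\,x)$ converges locally uniformly to the standard normal density, and there is an absolute constant $C$ with
\begin{equation}\label{eq:gamma}
\|\gamma_\ell'\|_1\le C\ell^{-1/2},\qquad\|\gamma_\ell''\|_1\le C\ell^{-1}\qquad(\ell\ge4).
\end{equation}
For the second bound, write $\gamma_\ell''=\gamma'_{\lfloor\ell/2\rfloor}*\gamma'_{\lceil\ell/2\rceil}$. We also need the Chernoff bound
\begin{equation}\label{eq:chernoff}
\Prob(|\Gamma_r-r|\ge x)\le2\exp\bigl(-\tfrac14\min\{x^2/r,x\}\bigr)\qquad(x>0).
\end{equation}

The next lemma says that an approximate square wave, once it is smoothed, crosses zero at exactly equidistant points and does so with a definite slope.

\begin{lemma}\label{lem:smooth}
There are absolute constants $C,\kappa>0$ with the following property. Let $\ell\in\N$, $W=\sqrt\ell$ and $P,b,\delta>0$ satisfy $\max\{1/W,\,W/P,\,b/W,\,\delta\}\le\kappa$. Put $J=\{t:\dist(t,P\Z)<b\}$.
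\begin{enumerate}[\upshape(a)]
\item We have $\one_J*\gamma_\ell\le Cb/W$.
\item Let $u:\R\to[-1,1]$ be measurable with $u(t+P)=-u(t)$ and $|u-S_P|\le2\cdot\one_J+2\delta$. Then there is $\theta\in\R$ such that
\[ S_P(t)\,(u*\gamma_\ell)(\theta+t)\ge\tfrac25\min\{1,\dist(t,P\Z)/W\}\qquad(t\in\R). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Every $h\in W^{1,1}(\R)$ satisfies $\sum_{i\in\Z}|h(t+iP)|\le\|h\|_1/P+\|h'\|_1$. Therefore
\[ \one_J*|h|\le2b\,(\|h\|_1/P+\|h'\|_1). \]
By \eqref{eq:gamma} this gives (a), and also $\one_J*|\gamma_\ell'|\le Cb/W^2$.

For (b), put $\Psi(x)=(u*\gamma_\ell)(\ell+Wx)$ and $\Psi_0(x)=(S_P*\gamma_\ell)(\ell+Wx)$. The preceding bounds show that
\[ \|\Psi-\Psi_0\|_\infty+\|\Psi'-\Psi_0'\|_\infty=O(\kappa). \]
Let $\Phi$ be the standard normal distribution function. We have $\Psi_0(x)=\E\,S_P(Wx+\ell-\Gamma_\ell)$, and $S_P$ equals the sign function on $(-P,P)\setminus\{0\}$. By the central limit theorem, $\Psi_0-(2\Phi-1)$ therefore tends to zero as $\kappa\to0$, uniformly on $|x|\le2P/(3W)$. Moreover,
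\[ \Psi_0'(x)=2W\sum_{i\in\Z}(-1)^i\gamma_\ell(\ell+Wx-iP). \]
Let $|x|\le1$. For $i\neq0$, bound the value of $\gamma_\ell$ by its average over the adjacent interval of length $P/2$ on the side of the mode. These intervals are disjoint, so the terms with $i\ne0$ contribute at most $4W/P$. Thus $\Psi_0'\to2\Phi'$ uniformly on $[-1,1]$.

For small $\kappa$ it follows that $\Psi'\ge2/5$ on $[-1,1]$, and that $\sign(x)\Psi(x)\ge1/2$ for $1\le|x|\le2P/(3W)$. In particular, $\Psi$ has a zero $x_0\in(-1,1)$. With $\theta=\ell+Wx_0$, the assertion holds for $|t|\le P/2$. Both of its sides have period $P$, so it holds for all $t$.
\end{proof}

\section{A Circuit that Keeps Time}\label{sec:clock}

For $k\in\N_0$ we put
\[ P_k=3^{5k^2}=243^{k^2},\qquad b_k=70^{k^2},\qquad\delta_k=e^{-k^4}. \]

Let $\tau\in\N$. The \emph{comb} with delay $\tau$ consists of three wires of lengths $\tau$, $2\tau$ and $3\tau$, which start from a common input and feed one majority node. For $k\ge1$, the \emph{regenerator} $R_k$ is the series connection of the combs with delays
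\[ \tau_i=2\cdot3^i,\qquad i=6k^2-1,\ 6k^2-2,\ \dots,\ 5(k-1)^2, \]
which a signal traverses in this order. The delays of the first $k^2$ combs are multiples of $2P_k$. These combs compare different periods of a wave close to $S_{P_k}$. The remaining combs convert $S_{P_k}$ into $S_{P_{k-1}}$ by Lemma~\ref{lem:triple}. Note that $\sum_i\tau_i\le729^{k^2}$.

The circuit $\mathscr C$ has one \emph{module} for each finite word $w$ over $\{0,\dots,8\}$. The length $j=|w|$ is the \emph{level} of the module. Module $w$ contains nine wires of length
\[ \ell_j=10^{j+3}, \]
which start from the outputs of the modules $w0,\dots,w8$, and a voter node whose inputs are the ends of these wires. If $j=4k^2$ for some $k\ge1$, then the voter node is followed by a copy of $R_k$, whose last node is the output of the module. Otherwise the voter node itself is the output.

\begin{definition}
For $k\geq1$, a signal $\xi$ is a \emph{$k$-wave} if
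\begin{enumerate}[(W1)]
\item the signal $-\xi(\,\cdot+P_k)$ has the same law as $\xi$, and
\item $\Prob\bigl(\xi(t)\ne S_{P_{k-1}}(t)\bigr)\le\delta_k$ whenever $\dist(t,P_{k-1}\Z)\ge b_k$.
\end{enumerate}
\end{definition}

Condition (W2) bounds the blur. The exact symmetry (W1) will prevent systematic errors, which averaging could not remove.

Fix a word $w$ of length $4k^2$ and let $h=4(k+1)^2-4k^2=8k+4$. The modules $wu$ with $|u|<h$ form a finite circuit, which we call \emph{stage $k$}. Its external inputs are the outputs of the $N=9^h$ modules $wu$ with $|u|=h$. We give $u=u_1\dots u_h$ the number $m=\sum_iu_i9^{i-1}\in\{0,\dots,N-1\}$. Finally, let
\[ (U_k\xi)(t)=-\xi(t+P_k). \]
The following proposition is the core of the paper.

\begin{prop}\label{prop:stage}
There is $k_0$ such that the following holds for all $k\ge k_0$. Let $\xi$ be a $(k+1)$-wave, and feed stage $k$ with independent signals $\xi_0,\dots,\xi_{N-1}$, where $\xi_m$ has the law of $U_k^m\xi$. Then a deterministic time shift of the output is a $k$-wave.
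\end{prop}
\begin{proof}
Write $n=k^2$, $P=P_k$ and $S=S_P$. All estimates below are for large $k$ and are uniform in $\xi$. We call a probability \emph{negligible} if it is at most $\exp(-(k+1)^4+O(k^2))$. A sum of $e^{O(k^2)}$ such terms is negligible, and a negligible probability is eventually smaller than $\delta_k$.

Stage $k$ is a tree of voter nodes followed by $R_k$. All paths from an external input to the root of this tree have the same number of nodes, namely
\[ \ell=\sum_{j=4k^2}^{4(k+1)^2-1}(\ell_j+1). \]
Let $\zeta$ be the signal at the root. With $W=\sqrt\ell$ and $\eps=b_k/(20W)$ we have
\begin{equation}\label{eq:sizes}
W=100^{n+O(k)},\qquad\eps=0.7^{\,n+O(k)},\qquad N\frac{b_k^2}{b_{k+1}^2}=\Bigl(\frac{81}{70}\Bigr)^{4k+2}.
\end{equation}

\emph{Step 1: Symmetry.} The ratio $P_{k+1}/P_k=3^{10k+5}$ is odd and divides $N=3^{16k+8}$. By (W1), $U_k^N\xi$ has the law of $\xi$. Hence applying $U_k$ to all inputs has, in law, the same effect as the cyclic permutation $m\mapsto m+1$ modulo $N$. This permutation preserves the congruences modulo $9^i$, so it is induced by an automorphism of the tree. Thus the law of the output is invariant under $U_k$. This is (W1), and it is preserved by time shifts.

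For the same reason, the function $u(t)=\frac1N\sum_m\E\,\xi_m(t)$ satisfies $u(t+P)=-u(t)$.

\emph{Step 2: Averaging in space.} Tracing $\zeta(t)$ backwards through the tree leads to a uniformly chosen input, after an independent delay with density $\gamma_\ell$. The conditional expectation of $\zeta(t)$, given the inputs, is therefore
\[ Z(t)=\frac1N\sum_{m}(\xi_m*\gamma_\ell)(t), \]
and $\E Z=u*\gamma_\ell$. Let $J=\{t:\dist(t,P\Z)<b_{k+1}\}$. Since $U_kS=S$, condition (W2) gives
\begin{equation}\label{eq:inputs}
\Prob(\xi_m(t)\ne S(t))\le\delta_{k+1}\qquad(t\notin J)
\end{equation}
for all $m$. By \eqref{eq:sizes}, Lemma~\ref{lem:smooth} applies with $b=b_{k+1}$ and $\delta=\delta_{k+1}$. It yields $\theta\in\R$ such that $S(t)\,\E Z(\theta+t)\ge4\eps$ whenever $\dist(t,P\Z)\ge b_k/2$.

For fixed $t$, decompose $((\xi_m-S)*\gamma_\ell)(\theta+t)=Y_m+Y_m'$, where $Y_m$ is the contribution of the restriction of $\xi_m-S$ to $J$. The $Y_m$ are independent, and $|Y_m|\le2Cb_{k+1}/W$ by Lemma~\ref{lem:smooth}(a). Hoeffding's inequality and \eqref{eq:sizes} give an absolute constant $c>0$ with
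\[ \Prob\Bigl(\Bigl|\frac1N\sum_m(Y_m-\E Y_m)\Bigr|\ge\eps\Bigr)\le2\exp\bigl(-c\,(81/70)^{4k+2}\bigr). \]
By \eqref{eq:inputs} we have $\E|Y_m'|\le2\delta_{k+1}$. So, by Markov's inequality, the corresponding probability for the $Y_m'$ is at most $4\delta_{k+1}/\eps$. Both bounds are negligible. Consequently, for each $t$ with $\dist(t,P\Z)\ge b_k/2$,
\begin{equation}\label{eq:bias}
S(t)Z(\theta+t)\ge2\eps\quad\text{except with negligible probability.}
\end{equation}

\emph{Step 3: Averaging in time.} Let $t_1,\dots,t_{3^n}$ be deterministic times with mutual distances at least $P$. Assume that $\dist(t_i,P\Z)\ge b_k/2$ and $S(t_i)=s$ for all $i$. We claim that the iterated majority of the values $\zeta(\theta+t_i)$ equals $s$, except with negligible probability.

By \eqref{eq:bias} we may condition on input signals for which $sZ(\theta+t_i)\ge2\eps$ for all $i$. Trace $\zeta(\theta+t_i)$ backwards, and let $\Gamma_r^{(i)}$ be the delay accumulated in the first $r$ nodes. Call the $i$th path \emph{tame} if $|\Gamma^{(i)}_r-r|\le P/3$ for all $r\le\ell$. By Kolmogorov's inequality, this fails with probability at most
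\[ 9W^2/P^2=(100/243)^{2n+O(k)}\le\eps/2. \]
Let $I_i$ be the indicator of the event that the $i$th path is tame and $\zeta(\theta+t_i)=s$. Then
\[ \Prob(I_i=1)\ge\frac{1+2\eps}2-\frac\eps2=\frac{1+\eps}{2}. \]

Assign to the root the depth one. To determine $I_i$, we follow the path until it either reaches an input or ceases to be tame. At a node of depth $r$, this only uses the rings and random choices in the open time interval of length $P$ centered at $\theta+t_i-r$. For each node, these intervals are disjoint for different $i$. Hence the $I_i$ are independent. Since majority is monotone and $\eps\geq0.69^n$, the claim follows from Lemma~\ref{lem:amplify}.

\emph{Step 4: The regenerator.} Fix $t$ with $\dist(t,P_{k-1}\Z)\ge b_k$, and let $D\le6n$ be the number of combs in $R_k$. The output at time $\theta+t$ is the iterated majority of the $3^D$ values $\zeta(\theta+t_\omega)$. Here $\omega=(\omega_i)\in\{1,2,3\}^D$ selects one wire in each comb, and the times $t_\omega$ depend only on the clocks in $R_k$.

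The path $\omega$ has $D+\sum_i\omega_i\tau_i\le4\cdot729^n$ nodes. We apply \eqref{eq:chernoff} with $x=b_k/3$ and note that $70^2>6\cdot729$. Except with negligible probability, we obtain
\begin{equation}\label{eq:times}
|t_\omega-\bar t_\omega|<b_k/2\quad\text{for all }\omega,\qquad\text{where }\bar t_\omega=t-\sum_i\omega_i\tau_i.
\end{equation}
Condition on clocks in $R_k$ for which \eqref{eq:times} holds. They are independent of $\zeta$. All $\tau_i$ are multiples of $P_{k-1}$, and so is $P$. Hence $\dist(\bar t_\omega,P\Z)\ge b_k$, and therefore
\[ \dist(t_\omega,P\Z)\ge b_k/2,\qquad S(t_\omega)=S(\bar t_\omega). \]

Fix $\omega'=(\omega_i)_{i<5n}$ and let the $n$ coordinates with $i\ge5n$ vary. These belong to the first $n$ combs, and hence to the innermost $n$ layers of the iterated majority. The resulting $3^n$ times $\bar t_\omega$ are distinct and congruent modulo $2P$. Thus the $t_\omega$ are at least $P$ apart, and $S$ has the same value
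\[ s(\omega')=S\Bigl(t-\sum_{i<5n}\omega_i\tau_i\Bigr) \]
at all of them. By Step 3, except with negligible probability, the innermost $n$ layers return $s(\omega')$ simultaneously for all $\omega'$. By Lemma~\ref{lem:triple}, applied once for each of the remaining combs, the iterated majority of the values $s(\omega')$ is $S_{P_{k-1}}(t)$. So the output, shifted by $\theta$, satisfies (W2).
\end{proof}

\begin{cor}\label{cor:wave}
Let $K>k\ge k_0$ and $|w|=4k^2$. The outputs of the modules of level $4K^2$ can be replaced by deterministic signals in such a way that the output of module $w$ is a $k$-wave.
\end{cor}
\begin{proof}
We use downward induction on $k$. It starts at $k=K$ with the deterministic signal $S_{P_{K-1}}$, which is a $K$-wave. The $N$ inputs of stage $k$ are produced by disjoint isomorphic subcircuits. By the induction hypothesis, there are deterministic signals that make such a subcircuit produce a $(k+1)$-wave $\xi$. In the $m$th subcircuit, we apply $U_k^m$ to these signals. The inputs of stage $k$ are then as required in Proposition~\ref{prop:stage}. A common time shift of all deterministic signals completes the induction.
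\end{proof}

\section{Periodic Orbits and the Peripheral Point Spectrum}\label{sec:main}

We first construct layouts. A \emph{walk} is a sequence of sites $x_0,x_1,\dots$ in which consecutive sites have distance at most one. A comb with delay $\tau$, whose input sits at $x_0$, can be laid along a walk $x_0,\dots,x_\tau$. For this, put the $r$th node of the wire of length $i\tau$ at $x_{\lceil r/i\rceil}$, and the majority node at $x_\tau$. Thus $R_k$ can be laid along any walk of length $\sum_i\tau_i$, with at most seven nodes per step. This length is even and at most $\ell_{4k^2}$.

Suppose that a module of level $j$ is given a \emph{base point} $g$ and a geodesic segment of length $\ell_j$ starting at $g$. We put its voter node at $g$. If there is a regenerator, we lay it along a walk that moves out along the segment and returns to $g$. So the output always sits at $g$. An incoming wire starts at the base point of another module. It follows a prescribed simple path of length at most $\ell_j$ to $g$. It then uses up its remaining length by moving out along the segment and back, pausing once if parity requires it. In this \emph{standard placement}, the number of nodes of one module at one site is bounded by an absolute constant.

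\begin{prop}\label{prop:group}
If $G$ is not virtually cyclic, then $\mathscr C$ has a layout in $G$.
\end{prop}
\begin{proof}
By the theorem of Wilkie and van den Dries \cite{wd}, a group in which some sphere of radius $r\ge1$ has at most $r$ elements is virtually cyclic. Hence $|B(r)|\ge r^2/2$ for $r\in\N$. Fix a geodesic ray $1=a_0,a_1,\dots$ in $G$, and a geodesic $[1,x]$ for each $x\in G$.

For every word $w$, choose $x_w$ uniformly in $B(10^{|w|})$, all choices being independent. Define the base points by $g_\emptyset=x_\emptyset$ and $g_{wd}=g_wx_{wd}$. For $|w|=j$, the standard placement puts module $w$ inside
\[ X_w=g_wY_w,\qquad Y_w=\{a_0,\dots,a_{\ell_j}\}\cup\bigcup_{d=0}^8[1,x_{wd}]. \]
It suffices to show that, almost surely, the number of sets $X_w$ containing a given site is bounded.

We have $|Y_w|\le2\ell_j$, and $Y_w$ does not depend on $x_w$. So for every $g\in G$, conditionally on all variables other than $x_w$, the probability of $g\in X_w$ is at most
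\[ \frac{2\ell_j}{|B(10^j)|}\le q_j,\qquad\text{where }q_j=4\cdot10^{3-j}. \]
Let $w_0,\dots,w_{50}$ be distinct words whose lengths $j_0\le\dots\le j_{50}$ have the same parity. The set $X_w$ depends only on the variables indexed by the prefixes of $w$, including $w$, and by $w0,\dots,w8$. Thus $X_{w_l}$ does not depend on $x_{w_i}$ for $i>l$. Integrating out $x_{w_{50}},\dots,x_{w_1}$ in turn and summing over the sites, we obtain
\[ \E\,|X_{w_0}\cap\dots\cap X_{w_{50}}|\le2\ell_{j_0}\,q_{j_1}\cdots q_{j_{50}}. \]
The sum over all such tuples is at most
\[ \sum_{j_0\ge0}9^{j_0}\cdot2\ell_{j_0}\Bigl(\sum_{j\ge j_0}9^jq_j\Bigr)^{50}\le C\sum_{j_0\ge0}(90\cdot0.9^{50})^{j_0}<\infty. \]
Hence, almost surely, only finitely many tuples have a common site. Apart from finitely many words, each site then belongs to $X_w$ for at most $50$ words of each parity.
\end{proof}

To obtain translation invariant measures on $\Z^2$, we need oscillating nodes with positive density. We therefore let many copies of $\mathscr C$ share their higher levels. A \emph{$j$-square} is a set $Q=z_Q+\{0,\dots,10^{j+1}-1\}^2$ with $z_Q\in10^{j+1}\Z^2$. We denote by $Q^+$ the $(j+1)$-square containing it. The circuit $\mathscr C_2$ has one module $(Q,w)$ for each word $w$ and each $|w|$-square $Q$. It is built like module $w$ of $\mathscr C$, with wires starting from the outputs of $(Q^+,w0),\dots,(Q^+,w8)$. The part of $\mathscr C_2$ that lies upstream of $(Q,w)$ is isomorphic to the part of $\mathscr C$ that lies upstream of $w$.

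\begin{prop}\label{prop:plane}
The circuit $\mathscr C_2$ has a layout in $\Z^2$ such that, for each word $w$, the outputs of the modules $(Q,w)$ occupy a coset of $10^{|w|+1}\Z^2$.
\end{prop}
\begin{proof}
For $w=w_1\dots w_j$, put
\[ c_w=9\cdot10^j+\sum_{i=1}^jw_i10^{i-1}. \]
Give $(Q,w)$ the base point $z_Q+(c_w,c_w)\in Q$ and a horizontal segment. The wire from $(Q^+,wd)$ to $(Q,w)$ follows the column of the first base point and then the row of the second. This path has length at most $2\cdot10^{j+2}\le\ell_j$.

The \emph{cross} of a module of level $j$ is the set of sites in the row or column of its base point at distance at most $\ell_j$ from it. In the standard placement, the nodes of a module lie in its own cross or in the crosses of the nine modules that feed it. Each module feeds at most $100$ others. So it remains to bound the number of crosses through a site.

An integer is congruent to $c_w$ modulo $10^{|w|+1}$ for at most one word $w$. Indeed, $w$ must be the string of its $10$-adic digits that precede the first digit $9$. Thus all base points in a given row or column belong to the same word $w$, and they are $10^{|w|+1}=\ell_{|w|}/100$ apart. Consequently, each site lies in at most $402$ crosses.
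\end{proof}

\begin{theorem}\label{thm:periodic}
If $G$ is not virtually cyclic, then there is a local semigroup of nearest neighbor type on $G$ with a non-constant periodic orbit. If $G=\Z^d$, $d\ge2$, the orbit can be chosen to consist of translation invariant measures.
\end{theorem}
\begin{proof}
Fix $k\ge k_0$ so large that $b_k\le P_{k-1}/2$ and $\delta_k\le1/4$. Fix a word $w$ of length $4k^2$, and put $t_i=(i+\frac12)P_{k-1}$ for $i\in\N_0$. Every $k$-wave $\xi$ satisfies $(-1)^i\,\E\,\xi(t_i)\ge1/2$.

For general $G$ we use the layout of $\mathscr C$ from Proposition~\ref{prop:group}, and we flag the output of module $w$. After a translation, this node sits at the identity. For $G=\Z^2$ we use the layout of $\mathscr C_2$ from Proposition~\ref{prop:plane}, and we flag the outputs of all modules $(Q,w)$. In both cases, let $(T(t))_{t\ge0}$ be the semigroup from Lemma~\ref{lem:layout}.

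For $K>k$, drive the modules of level less than $4K^2$ by the deterministic signals of Corollary~\ref{cor:wave}. In $\mathscr C_2$, we let these signals depend only on the word. Then every flagged node carries a $k$-wave. Let $\nu_K$ be the law of the configuration at time zero, where all unspecified spins are set to $1$.

Now start the autonomous system from this configuration, using the same clocks and choices at positive times. At a flagged node $v$ and a time $t>0$, the two systems agree unless some backward path from $(v,t)$ reaches level $4K^2$ before it reaches time zero. Such a path passes through at least $K$ nodes. There are at most $9^K$ choices for its first $K$ nodes, so this event has probability at most $(9t)^K/K!$. Let $f_v\in C(\Omega)$ be the spin in the slot of $v$. Since $T(t)f_v$ is continuous, any weak limit point $\nu$ of $(\nu_K)$ satisfies
\begin{equation}\label{eq:oscillate}
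(-1)^i\langle\nu,T(t_i)f_v\rangle\ge1/2\qquad(i\in\N_0)
\end{equation}
for all flagged nodes $v$. Moreover, the flags and instructions are deterministic under $\nu$.

Let $f\in C(\Omega)$ be the sum of the spins in the flagged slots at the identity. For $c>0$, consider the set
\[ \mathscr K_c=\bigl\{\mu:\ (-1)^i\langle\mu,T(t_i)f\rangle\ge c\text{ for all }i\in\N_0\bigr\} \]
of probability measures. It is compact, convex and invariant under $T(2P_{k-1})'$, and it contains no invariant measure. For general $G$ we have $\nu\in\mathscr K_{1/2}$. By the Markov--Kakutani theorem, $T(2P_{k-1})'$ has a fixed point in $\mathscr K_{1/2}$. Its orbit is periodic and not constant.

For $G=\Z^2$, the flagged sites have density $L^{-2}$, where $L=10^{|w|+1}$. Average the translates of $\nu$ over large squares and pass to a limit point. By \eqref{eq:oscillate}, this gives a translation invariant element of $\mathscr K_c$ with $c=L^{-2}/2$. We apply the Markov--Kakutani theorem to the set of translation invariant elements of $\mathscr K_c$. For $d>2$, we run independent copies of the planar system on all parallel planes.
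\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
Virtually cyclic groups have at most linear growth, so (i) implies (ii) by Theorem~\ref{thm:mountford}. Assume (ii). As $C(\Omega)$ is dense in $L^2(m)$, we have $T(t)(T(\tau)-I)h\to0$ for all $h\in L^2(m)$. If $h\neq0$ and $T(t)h=e^{i\alpha t}h$, this forces $e^{i\alpha\tau}=1$ for all $\tau>0$. Hence $\alpha=0$, and (iii) holds. Lemma~\ref{lem:eigen} shows that (iii) implies (iv). Theorem~\ref{thm:periodic} shows that (iv) implies (i), and it contains the final assertion.
\end{proof}

\begin{rem}
\begin{enumerate}[(a)]
\item On $\Z^2$ two states per site suffice, if an arbitrary finite range is allowed. Encode the states in binary so that each spin is one bit, and represent a site by a large square of even side length. In this square, put ones at $(0,0)$ and $(1,0)$, the bits of the code at the positions $(2i,2)$, and zeros elsewhere. Horizontally adjacent ones occur only at the corners, so each cell can read its role from a bounded neighborhood. We set its rate to zero if that neighborhood is not of this form. The finitely many translates of the encoded orbit live on disjoint sets. Their average is therefore a non-constant periodic orbit of translation invariant measures.

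\item For fixed instructions, the spin dynamics in Theorem~\ref{thm:periodic} is monotone and commutes with the global spin flip. Neither property prevents periodicity.

\item The semigroups obtained from Theorem~\ref{thm:periodic} and Lemma~\ref{lem:eigen} are positive, irreducible and contractive, and they fix the constant functions. Thus the domination hypothesis in the spectral and convergence theorems of \cite{gerlach} can be replaced by finite range interaction exactly to the following extent: the peripheral point spectrum is then automatically trivial on virtually cyclic groups, and on every other group both conclusions can fail.

\item The construction needs instructions that are stored without errors, and wires that copy without errors. It remains open whether a local semigroup on $\Z^2$ with $c_a>0$ for all $a$ can have a non-constant periodic orbit.
\end{enumerate}
\end{rem}

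\appendix

\section{The Theorem of Mountford, Ram\'irez and Varadhan}

The following result is essentially contained in \cite{mountford,rv}. The proof uses their idea of changing the speed of the process inside a light cone.

\begin{theorem}\label{thm:mountford}
Suppose that $|B(r)|=O(r)$ as $r\to\infty$. Then every local semigroup on $G$ satisfies $\|T(t+\tau)f-T(t)f\|_\infty\to0$ as $t\to\infty$, for all $f\in C(\Omega)$ and $\tau>0$.
\end{theorem}
\begin{proof}
By density, we may assume that $f$ and all $c_a$ depend only on the coordinates in $B(r)$ for some $r\ge1$. Choose $\lambda>\sup\sum_ac_a$. Let $\Pi$ be a Poisson process on $G\times[0,t]$ with intensity $\lambda$ at each site, whose points carry independent uniform marks. In the usual graphical construction, a point $(g,s)$ updates the site $g$ as a function of its mark and of the coordinates in $gB(r)$. We let $s$ denote the time remaining, so the points are processed in order of decreasing $s$. Starting from $\eta$, the expected final value of $f$ is $T(t)f(\eta)$.

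Let $R$ be large and $t\ge R^2$. Put $\beta(s)=\tau/(s\log R)$ on $[R,R^2]$ and $\beta(s)=0$ elsewhere. Then $\int\beta=\tau$ and $\beta\le1$. Let $\Pi'$ be obtained from $\Pi$ by adding independent points with intensity $\lambda\beta(s)$. By a time change, $\Pi'$ yields the expected value $T(t+\tau)f(\eta)$. Put $v=4e\lambda r|B(r)|$, and let $\Pi''$ be obtained by adding only those new points $(g,s)$ for which $|g|\le vs$.

The processes $\Pi'$ and $\Pi''$ give the same value of $f$ unless $\Pi'$ contains points $(g_1,s_1),\dots,(g_n,s_n)$ with
\[ s_1<\dots<s_n,\qquad|g_1|\le r,\qquad|g_i^{-1}g_{i+1}|\le r,\qquad|g_n|>vs_n\ge vR. \]
In that case $n>vR/r$ and $s_n<nr/v$. The expected number of such chains is at most
\[ \sum_{n>vR/r}\frac{(2\lambda|B(r)|\,nr/v)^n}{n!}\le\sum_{n>vR/r}2^{-n}. \]
On the other hand, the law of $\Pi''$ has a density $\varrho$ with respect to the law of $\Pi$, and
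\[ \E\varrho^2=\exp\Bigl(\lambda\int_R^{R^2}\beta(s)^2\,|B(vs)|\,ds\Bigr)=\exp\bigl(O(1/\log R)\bigr). \]
Hence $\E|\varrho-1|\to0$ as $R\to\infty$. Both estimates are uniform in $\eta$ and in $t\ge R^2$, which proves the assertion.
\end{proof}

\end{document}
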